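# Universality of the spectral radius for products of independent random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nemish proved that the spectral radius of a product of a fixed number of independent random matrices with subexponential entries tends to 1. For complex entries with $\mathbb E\xi^2=0$ we find its limiting distribution. For $N^\gamma$ factors of size $N$, with $0\le\gamma<1$, the fluctuations are Gumbel provided the entries have a bounded moment of order greater than $4(2+\gamma)/(3+\gamma)$. This exponent is optimal, and equals $8/3$ for a fixed number of factors. When third moments vanish, we also prove universality of the transition from Gumbel to Gaussian fluctuations, which occurs when the number of factors is of order $N$. For arbitrary real or complex entries we prove convergence to 1 at a nearly optimal rate.

## 1. Results

Let $n=n(N)\ge1$, and let $X_1,\dots,X_n$ be $N\times N$ matrices whose entries are jointly independent. Write each entry as $\xi/\sqrt N$. The law of $\xi$ may depend on the position and on $N$. We assume that, uniformly over the entries,

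$$
\mathbb E\xi=0,\qquad \mathbb E|\xi|^2=1,\qquad \mathbb E|\xi|^\alpha\le N^{o(1)}. \tag{M$_\alpha$}
$$

Let $\rho_N$ be the spectral radius of $X_1\cdots X_n$, and let $\rho_N^{\rm Gin}$ be the same quantity for standard complex Gaussian $\xi$. Put

$$
\sigma=\sqrt{\frac nN},\qquad D_N=\frac{\log\rho_N^2}{\sigma}+\frac\sigma2,\qquad \alpha_c(\gamma)=\frac{4(2+\gamma)}{3+\gamma}.
$$

### Earlier results

Nemish [Nem] proved that $\rho_N\to1$ almost surely for fixed $n$, assuming uniformly subexponential tails. For fixed $n$ and i.i.d. entries, Coston, O'Rourke and Wood [COW] excluded outliers under a finite fourth moment. For entries with exponential tails, Han's small deviation bound [Han], applied to the cyclic linearisation, gives $\rho_N\le\exp(Cn\log N/\sqrt N)$ with high probability.

More is known for a single matrix. For i.i.d. entries, two moments suffice for $\rho_N\to1$ in probability [BCG]. The rate $N^{-1/2+\varepsilon}$ was obtained in [AEK], assuming all moments are finite. Cipolloni, Erdős and Xu [CEX] proved the Gumbel law for one complex i.i.d. matrix with $\mathbb E\xi^2=0$ and all moments finite.

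For $n\ge2$, limit laws in this model were, to my knowledge, known only for Gaussian entries. They are due to Jiang and Qi [JQ]. We state them on the logarithmic scale, as in Ma and Meng [MM]. For complex Gaussian entries and $n\le N\sqrt{\log N}$:

- **(a)** If $\sigma\to0$ and $L=\log(N/n)$, then $\mathbb P\big(\sqrt L\,D_N-L+\log(\sqrt{2\pi}L)\le y\big)\to e^{-e^{-y}}$.
- **(b)** If $\sigma\to\sigma_0\in(0,\infty)$, then $\mathbb P(D_N\le y)\to\prod_{k\ge0}\Phi(y+k\sigma_0)$.
- **(c)** If $\sigma\to\infty$, then $\mathbb P(D_N\le y)\to\Phi(y)$.

Here $\Phi$ is the standard normal distribution function. Jiang and Qi asked whether these laws are universal.

### New results

**Theorem 1 (universality).** Assume (M$_\alpha$), $\mathbb E\xi^2=0$, and one of the following.

1. $n\le N^{\gamma+o(1)}$ for some $\gamma\in[0,1)$, and $\alpha>\alpha_c(\gamma)$.
2. $n\le N\sqrt{\log N}$, $\alpha>3$, and $\mathbb E\xi^3=\mathbb E\xi^2\bar\xi=0$.

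Then

$$
\sup_{x}\big|\mathbb P(\rho_N\le x)-\mathbb P(\rho_N^{\rm Gin}\le x)\big|\longrightarrow0. \tag{1}
$$

In particular, (a), (b) and (c) hold for $\rho_N$.

For fixed $n$, the Gumbel law therefore holds with $8/3+\varepsilon$ moments. This improves on [CEX] even for $n=1$.

**Theorem 2 (optimality).** Let $n=\lfloor N^\gamma\rfloor$ with $\gamma\in[0,1)$; for $\gamma=0$, any fixed $n$ is allowed. There is a rotation-invariant law, independent of $N$, with variance 1 and $\mathbb E|\xi|^{\alpha_c(\gamma)}<\infty$, such that for i.i.d. entries with this law the distance in (1) has $\limsup$ equal to 1. For $n=N$, the same failure occurs for a rotation-invariant law with all moments of order less than 3 finite.

The last result puts no condition on $\mathbb E\xi^2$. It covers real entries and every ensemble in [Nem].

**Theorem 3 (general entries).** Let $n\le N^{\gamma+o(1)}$ with $\gamma\in[0,1)$, and assume (M$_\alpha$) with $\alpha>\alpha_c(\gamma)$. Then, for every $\varepsilon>0$,

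$$
\mathbb P\big(|\rho_N-1|\le N^\varepsilon\sqrt{n/N}\big)\to1 .
$$

If (M$_\alpha$) holds for every $\alpha$, then $\mathbb P(\rho_N>1+N^\varepsilon\sqrt{n/N})=O(N^{-A})$ for every $A$. In that case the upper bound holds almost surely for all large $N$.

I do not identify the limit law for real entries, and I do not know whether the third-moment condition in Theorem 1(2) can be removed.

**Method.** The number of eigenvalues outside a circle is locally constant on the set of matrices whose resolvent is bounded on that circle. After multiplication by a cutoff in a suitable norm of the resolvent, it becomes a smooth function of the entries. The norm is chosen so that the cutoff itself controls all errors in a Lindeberg replacement. A resolvent estimate is then needed only for Gaussian matrices. No Hermitisation or local law is used.

Several tools are borrowed: the linearisation of [BJW], Lindeberg replacement and its use to propagate regularity bounds as in [TV], the interpolation of [KY], orthogonality of minors as in [BCG], and path encoding in the style of [FK].

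**Conventions.** Throughout, $N$ is large. We write $a\lesssim b$ if $a\le N^{o(1)}b$, uniformly in the free variables. A quantity is *negligible* if it is $O(N^{-A})$ for every $A$. The letter $K$ denotes quantities bounded by $(\log N)^C$.

## 2. A comparison principle

In this section $2<\alpha\le4$, $m=\lceil\alpha\rceil-1$, $n\le N^2$, $r\in[1/2,2]$ and $1\le\ell\le\sqrt N/\log N$.

Index $nN\times nN$ matrices by $\mathbb Z_n\times[N]$, and call the first coordinate of an index its *layer*. Let $\mathcal E$ be the set of pairs $e=(i,j)$ for which $j$ lies in the layer following that of $i$. Let $E_e$ be the corresponding matrix unit.

Let $\mathbf X$ be the matrix supported on $\mathcal E$ whose $(a,a+1)$ block is $X_a$. Then

$$
\det(z-\mathbf X)=\det(z^n-X_1\cdots X_n).
$$

Let $\nu(\mathbf X)$ be the number of eigenvalues of modulus greater than $r$. Thus $\nu(\mathbf X)=0$ exactly when $\rho_N\le r^n$.

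Let $\Gamma=\{|z|=r\}$. For a continuous matrix function $A$ on $\Gamma$, define

$$
|A|_{uv}=\sup_{z\in\Gamma}|A_{uv}(z)|,\qquad
[A]_{kl}=\Big(\sum_{a,b\in\mathbb Z_n}|A|_{(a,k),(b,l)}^{2\alpha}\Big)^{1/(2\alpha)},
$$

$$
\|A\|^\alpha=\sum_{k,l\in[N]}[A]_{kl}^\alpha+\sum_{(i,j)\in\mathcal E}|A|_{ji}^\alpha .
$$

This defines a norm. Write $G=G_{\mathbf X}=(z-\mathbf X)^{-1}$, and set $\|G\|=\infty$ if $\mathbf X$ has an eigenvalue on $\Gamma$.

**Proposition 4.** Let $\mathbf X=(x_e)$ and $\mathbf Y=(y_e)$ be supported on $\mathcal E$, with independent centred entries of variance $1/N$. Suppose that each $y_e$ is Gaussian as a vector in $\mathbb R^2$, and that the moments of $x_e$ and $y_e$ agree up to order $m$. Put $\mu=\max_e\mathbb E(|x_e|^\alpha+|y_e|^\alpha)$. Then for every $S\subset\mathbb Z$,

$$
\big|\mathbb P(\nu(\mathbf X)\in S)-\mathbb P(\nu(\mathbf Y)\in S)\big|\le\mathbb P(\|G_{\mathbf Y}\|>\ell)+K\mu\ell^\alpha .
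$$

### 2.1 Changing one entry

For $e=(i,j)$, let $U_e=GE_eG$, so that $(U_e)_{uv}=G_{ui}G_{jv}$. Put

$$
\theta_e(\mathbf X)=|G|_{ji}+\|U_e\|/\ell .
$$

The following inequality is the reason for our choice of norm.

**Lemma 5.** We have $\sum_e\|U_e\|^\alpha\le2\|G\|^{2\alpha}$. Consequently, if $\|G\|\le6\ell$, then $\sum_e\theta_e^\alpha\le C\ell^\alpha$.

*Proof.* For $e=((c,s),(c+1,t))$,

$$
[U_e]_{kl}^\alpha\le\Big(\sum_a|G|_{(a,k),(c,s)}^{2\alpha}\Big)^{1/2}\Big(\sum_b|G|_{(c+1,t),(b,l)}^{2\alpha}\Big)^{1/2}.
$$

By Cauchy–Schwarz, the sum of this over $c$ is at most $[G]_{ks}^\alpha[G]_{tl}^\alpha$. For the second part of the norm, Cauchy–Schwarz gives

$$
\sum_{c,d}|G|_{(d+1,k),(c,s)}^\alpha\,|G|_{(c+1,t),(d,l)}^\alpha\le[G]_{ks}^\alpha[G]_{tl}^\alpha .
$$

Sum both bounds over $k,s,t,l$. ∎

Fix $c_0>0$ such that $\|G\|\le6\ell$ and $|x|\le c_0/\ell$ imply $|x|\theta_e\le1/8$ for all $e$.

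Suppose that $\|G\|<\infty$ and $|x|\theta_e\le1/2$. Let $\mathbf X'=\mathbf X+xE_e$. We have $\det(z-\mathbf X')=(1-xG_{ji})\det(z-\mathbf X)$, so no eigenvalue meets $\Gamma$ along the segment from $\mathbf X$ to $\mathbf X'$. Hence

$$
\nu(\mathbf X')=\nu(\mathbf X),\qquad G'=G+\frac{xU_e}{1-xG_{ji}},\qquad \|G'-G\|\le2|x|\theta_e\ell . \tag{2}
$$

In passing from $G$ to $G'$, column $i$ and row $j$ are divided by $1-xG_{ji}$. Therefore

$$
\theta_e(\mathbf X)\le4\theta_e(\mathbf X'). \tag{3}
$$

### 2.2 A smooth cutoff

**Lemma 6.** There is a $C^m$ function $H$ on our normed space, with values in $[0,1]$, such that:

- Its derivatives of order at most $m$ are bounded by $K$.
- The Taylor polynomial of order $m$ at $A$ approximates $H(A+B)$ within $K\|B\|^\alpha$.
- For a resolvent $G$, we have $H(G/\ell)=1$ if $\|G\|\le\ell$, and $H(G/\ell)=0$ if $\|G\|>4\ell$.

*Proof.* Let $\Gamma'$ consist of $N^{20}$ equally spaced points of $\Gamma$, and let $q=20\log_2N$. Define $\|\cdot\|_*$ by replacing each supremum over $\Gamma$ with the $q$-norm over $\Gamma'$. Then $\|A\|_*\le2\|A\|$. Set $H(A)=\chi(\|A\|_*^\alpha)$, where $0\le\chi\le1$ is smooth, equal to 1 on $[0,2^\alpha]$, and equal to 0 on $[3^\alpha,\infty)$.

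If $\|G\|_*\le3\ell$, then $G$ has operator norm at most $N^4$ on $\Gamma'$. By the resolvent identity, it varies by $O(N^{-12})$ between neighbouring points of $\Gamma'$. Hence $\|G\|\le3\ell+1\le4\ell$. This proves the third property.

The first two follow from the classical smoothness of iterated $p$-norms. We check the constants. Call a norm $\omega$ *regular* if it is $C^4$ away from zero and $\|D^k\omega\|\le K\omega^{1-k}$ for $k\le4$, with derivatives measured in $\omega$. The modulus on $\mathbb C$ is regular.

Suppose the norms $\omega_s$ are uniformly regular and $4<p\le C\log N$. Then $\omega_s^p$ is $C^4$ everywhere, with $\|D^k\omega_s^p\|\le K\omega_s^{p-k}$. By Hölder's inequality, $\omega^p=\sum_s\omega_s^p$ satisfies the same bounds on the direct sum, whatever the number of summands. By the chain rule, $\omega$ is regular. Applying this with $p=q$ and then with $p=2\alpha$ shows that $\|\cdot\|_*^\alpha$ is a sum of $\alpha$-th powers of regular norms.

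For regular $\omega$, the function $\omega^\alpha$ is $C^m$, and $\|D^k\omega^\alpha\|\le K\omega^{\alpha-k}$ away from zero for $k\le m+1$. It follows that

$$
\|D^m\omega^\alpha(A+B)-D^m\omega^\alpha(A)\|\le K\omega(B)^{\alpha-m}.
$$

Indeed, integrate $D^{m+1}$ if $\omega(B)\le\omega(A)/2$, and otherwise bound the two terms separately. Hölder's inequality transfers this estimate, and the derivative bounds for $k\le m$, to $\|\cdot\|_*^\alpha$. Thus $H$ has bounded derivatives and $D^mH$ is $(\alpha-m)$-Hölder, all with constant $K$. ∎

### 2.3 Proof of Proposition 4

Define

$$
F(\mathbf X)=\mathbf 1\{\nu(\mathbf X)\in S\}\,H(G_{\mathbf X}/\ell),
$$

with $F=0$ when $\|G\|=\infty$. Take $\mathbf X$ and $\mathbf Y$ independent. Let $\mathbf X^t$ have entry $x_e$ with probability $t$ and $y_e$ otherwise, independently over $e$. Let $Z_e$ be $\mathbf X^t$ with entry $e$ set to zero. Then

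$$
\frac d{dt}\mathbb EF(\mathbf X^t)=\sum_e\mathbb E\Delta_e,\qquad \Delta_e=F(Z_e+x_eE_e)-F(Z_e+y_eE_e).
$$

We only need a lower bound for this derivative.

*Case 1: $\|G_{Z_e}\|>5\ell$.* If $F(Z_e+y_eE_e)\ne0$, then the resolvent of $Z_e+y_eE_e$ has norm at most $4\ell$. Applying (2) to that matrix forces $|y_e|>c_0/\ell$. Therefore $\Delta_e\ge-\mathbf 1\{|y_e|>c_0/\ell\}$. Since $y_e$ is Gaussian and $\ell\le\sqrt N/\log N$, the total loss from this case is negligible.

*Case 2: $\|G_{Z_e}\|\le5\ell$.* Write $\theta=\theta_e(Z_e)$. For $\theta|x|\le1/2$, (2) shows that adding $xE_e$ leaves $\nu$ unchanged and changes $G/\ell$ by $\sum_{k\ge1}x^kB_k$, where $\|B_k\|\le\theta^k$. Insert this into the Taylor expansion of $H$ and keep the terms of degree at most $m$ in $x,\bar x$. This gives a polynomial $Q$, depending only on $Z_e$, such that

$$
|F(Z_e+xE_e)-Q(x)|\le K(\theta|x|)^\alpha . \tag{4}
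$$

The part of $Q$ of degree $k$ is bounded by $K(\theta|x|)^k$. Since $0\le F\le1$ and $m<\alpha$, (4) also holds when $\theta|x|>1/2$. Moment matching now gives

$$
|\mathbb E(\Delta_e\mid Z_e)|\le K\mu\,\theta_e(Z_e)^\alpha .
$$

Entry $e$ of $\mathbf X^t$ is independent of $Z_e$. With probability at least $3/4$, its modulus is at most $2/\sqrt N\le c_0/\ell$. By (2), (3) and Lemma 5,

$$
\sum_e\mathbb E\big[\theta_e(Z_e)^\alpha;\ \|G_{Z_e}\|\le5\ell\big]
\le C\,\mathbb E\Big[\sum_e\theta_e(\mathbf X^t)^\alpha;\ \|G_{\mathbf X^t}\|\le6\ell\Big]\le C\ell^\alpha . \tag{5}
$$

Since $\mu\ge N^{-2}$, the two cases together give $\mathbb EF(\mathbf X)\ge\mathbb EF(\mathbf Y)-K\mu\ell^\alpha$. Hence

$$
\mathbb P(\nu(\mathbf X)\in S)\ge\mathbb P(\nu(\mathbf Y)\in S)-\mathbb P(\|G_{\mathbf Y}\|>\ell)-K\mu\ell^\alpha .
$$

Apply this also to the complement of $S$. ∎

### 2.4 The Gaussian estimate we need

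Let $\mathcal R_\varepsilon$ be the event that $\mathbf Y$ has no eigenvalue on $\Gamma$ and

$$
|G_{\mathbf Y}|_{uv}\le N^{3\varepsilon}\big((nN)^{-1/4}+\delta_{uv}\big)\quad\text{for all }u,v.
$$

On $\mathcal R_\varepsilon$ we have $\|G_{\mathbf Y}\|\le\ell_0$, where

$$
\ell_0^\alpha=CN^{3\alpha\varepsilon}\big(nN^2(nN)^{-\alpha/4}+N\sqrt n\big).
$$

Under (M$_\alpha$),

$$
\mu\ell_0^\alpha\lesssim N^{3\alpha\varepsilon}\big(n^{1-\alpha/4}N^{2-3\alpha/4}+n^{1/2}N^{1-\alpha/2}\big).
$$

Suppose $n\le N^{\gamma+o(1)}$ with $0\le\gamma\le1$. The first term in the bracket decays polynomially if $\alpha>\alpha_c(\gamma)$. The second does if $\alpha>2+\gamma$, and $2+\gamma\le\alpha_c(\gamma)$. So for $\alpha_c(\gamma)<\alpha\le4$ and small $\varepsilon$, there is $c>0$ such that

$$
K\mu\ell_0^\alpha\le N^{-c},\qquad \ell_0\le N^{1/2-c}. \tag{6}
$$

## 3. The resolvent of a Ginibre product near its spectral radius

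In this section $n\le N\sqrt{\log N}$, and the blocks $Y_a$ of $\mathbf Y$ are complex Ginibre matrices with entry variance $1/N$. Let $d=d_N$ satisfy

$$
-C\le d\le C\sqrt{\log N},\qquad e^{-d^2/2}\le C\sigma\log N. \tag{7}
$$

Put $s=\sigma d-\sigma^2/2$ and $r=e^{s/(2n)}$. Then $e^{|s|}\lesssim1$ and $r\to1$.

**Proposition 7.** For every $\varepsilon\in(0,1/4)$, we have $\mathbb P(\mathcal R_\varepsilon)\to1$.

Throughout the proof,

$$
h=\sigma N^{-\varepsilon},\qquad \beta_k=\prod_{j=1}^k(1-j/N).
$$

For $t=s+O(h)$, the bound $\beta_k\le e^{-k(k+1)/(2N)}$ gives

$$
\beta_k^ne^{-kt}\le e^{-\sigma^2k^2/2+C\sigma k},\qquad
\sum_{k<N}(k+1)^j\beta_k^ne^{-kt}\lesssim\sigma^{-j-1}\quad(j=0,1). \tag{8}
$$

### 3.1 Moduli of the eigenvalues

We use Kostlan's theorem for products, for which see [JQ]. The set of values $\log|\lambda|^2$, over the eigenvalues $\lambda$ of $Y_1\cdots Y_n$, has the law of $\{S_0,\dots,S_{N-1}\}$. Here the $S_k$ are independent, and $S_k$ is a sum of $n$ independent copies of $\log(\mathrm{Gamma}(N-k)/N)$.

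If $p_0$ is the density of $S_0$, then $S_k$ has density $\beta_k^ne^{-kt}p_0(t)$. We claim that

$$
p_0(t)\lesssim1\qquad\text{for }t=s+O(h). \tag{9}
$$

Write $t=\sigma d'-\sigma^2/2$ and $\zeta=d'/\sigma$. Stirling's formula gives

$$
\log\mathbb Ee^{\zeta S_0}=\tfrac12\sigma^2(\zeta^2-\zeta)+O\big(n(1+|\zeta|)^3/N^2\big),
$$

and the error is $o(1)$. The product formula for the Gamma function gives, for real $u$,

$$
|\mathbb Ee^{(\zeta+iu)S_0}|\le\big(1+u^2/(9N^2)\big)^{-nN/2}\,\mathbb Ee^{\zeta S_0}.
$$

By Fourier inversion, $p_0(t)\le C\sigma^{-1}e^{-\zeta t}\mathbb Ee^{\zeta S_0}\le C\sigma^{-1}e^{-d'^2/2}$. Since $d'=d+O(N^{-\varepsilon})$, (9) follows from (7).

By (8) and (9), the expected number of $S_k$ in $[s-h,s+h]$ is $\lesssim N^{-\varepsilon}$. So with probability $1-o(1)$,

$$
|S_k-s|>h\quad\text{for all }k. \tag{10}
$$

Next, $\mathbb P(S_k>t)\le\beta_k^ne^{-kt}$ for every $t$. By (8), with probability $1-o(1)$ we have $S_k\le s-\sigma^2k/4$ for all $k>\sigma^{-1}\log^2N$.

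Write $G^{ab}$ for the blocks of $G$. On these two events, for all $a$ and all $z\in\Gamma$,

$$
\frac{|\operatorname{tr}G^{aa}(z)|}N\le\frac CN\sum_k\frac1{\min(1,|S_k-s|)}
\lesssim\frac1N\Big(\frac1{\sigma h}+N+\frac1{\sigma^2}\Big)\lesssim N^\varepsilon . \tag{11}
$$

### 3.2 One column of the resolvent

Let $t$ be uniform on $[s-h,s+h]$ and $\vartheta$ uniform on $[0,2\pi]$, independent of each other and of the matrices. Write $\tilde{\mathbb P}$ and $\tilde{\mathbb E}$ when this extra randomness is included. Put

$$
w=e^{-t/2-i\vartheta},\qquad A=I-wY_n\cdots Y_1.
$$

For a unit vector $\mathbf e$, let $y=A^{-1}\mathbf e$ and $\hat y=y/|y|$. Define

$$
V=|y|^{-2}=|A\hat y|^2,\qquad W_a=\log|Y_a\cdots Y_1\hat y|^2,\qquad T=\exp\max_{0\le a\le n}|W_a|.
$$

**Lemma 8.** We have $\tilde{\mathbb P}(V\le x)\lesssim x$ for $0<x\le h$. For every fixed $p$ and large $N$, we have $\tilde{\mathbb E}T^p\le N^2$.

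*Proof.* **Step 1: change of variables.** By unitary invariance we may take $\mathbf e=g/|g|$, with $g$ an independent standard complex Gaussian vector. Given $A$, the vector $A^{-1}g$ has density $\pi^{-N}|\det A|^2e^{-|Ay|^2}$. Integrating out the radius shows that $\hat y$ has density $|\det A|^2|A\hat y|^{-2N}$ with respect to the uniform probability measure on the sphere. Using unitary invariance again, for $f\ge0$,

$$
\tilde{\mathbb E}f(V,T)=\mathbb E_0\big[f(V,T)\,|\det A|^2V^{-N}\big]. \tag{12}
$$

Under $\mathbb E_0$, the matrices and $w$ keep their laws, but $V$, $W_a$ and $T$ are computed with $\hat y=\mathbf e_1$.

Under this measure, $W_a$ is a random walk with steps $\log(\mathrm{Gamma}(N)/N)$. In particular $W_n$ has density $p_0$. For fixed real $p$, we have $\mathbb E_0e^{pW_a}=e^{O(\sigma^2)}$. Doob's inequality for the exponential martingales therefore gives

$$
\mathbb E_0T^p\lesssim1 . \tag{13}
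$$

The direction $\omega$ of $Y_n\cdots Y_1\mathbf e_1$ is uniform and independent of the walk. Write $A\mathbf e_1=\sqrt V\,u$ with $|u|=1$.

**Step 2: the determinant.** Condition on $w$ and on all the vectors $Y_a\cdots Y_1\mathbf e_1$. Denote the conditional expectation by $\mathbb E'$. We show that

$$
\mathbb E'|\det A|^2\lesssim VT^2\big(1+|u_1|^2/\sigma\big). \tag{14}
$$

Choose unitary matrices $O_a$ whose first columns are the directions of these vectors, with $O_0=I$. The matrix $\tilde Y_a=O_a^*Y_aO_{a-1}$ has first column $e^{(W_a-W_{a-1})/2}\mathbf e_1$. All the other entries of the $\tilde Y_a$ are independent complex Gaussians of variance $1/N$.

Let $Q$ be $\tilde Y_n\cdots\tilde Y_1$ with its first column set to zero, and let $B=O_n^*[\sqrt Vu,\mathbf e_2,\dots,\mathbf e_N]$. Then $O_n^*A=B-wQ$, and

$$
\det(B-wQ)=\sum_k\ \sum_{|I|=|J|=k,\ 1\notin J}\pm w^k\det Q[I,J]\,\det B[I^c,J^c].
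$$

The law of $Q$ is unchanged if rows $2,\dots,N$, or columns $2,\dots,N$, are permuted or multiplied by phases. Distinct minors of $Q$ are therefore orthogonal. Moreover, $\mathbb E'|\det Q[I,J]|^2$ depends only on $k$ and on whether $1\in I$.

Fix $J\not\ni1$ of size $k$. Let $q_a$ and $q_a'$ be the sums of $\mathbb E'|\det(\tilde Y_a\cdots\tilde Y_1)[I,J]|^2$ over $I\not\ni1$ and over $I\ni1$, respectively. For a single factor,

$$
\mathbb E'|\det\tilde Y_a[I,I']|^2=
\begin{cases}
k!/N^k,&1\notin I',\\
e^{W_a-W_{a-1}}(k-1)!/N^{k-1},&1\in I\cap I',\\
0,&1\in I'\setminus I.
\end{cases}
$$

The Cauchy–Binet formula and orthogonality of minors give

$$
q_a=\beta_kq_{a-1},\qquad q_a'=\beta_{k-1}\Big(\frac kNq_{a-1}+e^{W_a-W_{a-1}}q_{a-1}'\Big),
$$

with $q_0=1$ and $q'_0=0$. Hence $q_n=\beta_k^n$ and $q_n'\le k\sigma^2T^2\beta_{k-1}^n$. For $k=0$ the primed terms are absent.

Sums of squared minors of $B$ are Gram determinants:

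$$
\sum_I|\det B[I^c,J^c]|^2=V\Big(|u_1|^2+\sum_{j\in J}|u_j|^2\Big),\qquad
\sum_{I\ni1}|\det B[I^c,J^c]|^2=\sum_{j\in J}|\omega_j|^2 .
$$

For the second identity, deleting row 1 amounts to projecting onto $\omega^\perp$, and $\sqrt Vu$ has the same projection as $\mathbf e_1$. This observation also gives $1-|\omega_1|^2\le V$.

The averages of these two expressions over $J$ are therefore at most $V(|u_1|^2+k/(N-1))$ and $kV/(N-1)$. Since $\binom{N-1}k/\binom{N-1}{k-1}=(N-k)/k$, we obtain

$$
\mathbb E'|\det A|^2\le V\sum_{k<N}e^{-kt}\Big[\beta_k^n\Big(|u_1|^2+\frac k{N-1}\Big)+k\sigma^2T^2\beta_{k-1}^n\Big].
$$

Now (14) follows from (8) and $\sigma^{-2}\le N$.

**Step 3: integration.** Put

$$
v=wY_n\cdots Y_1\mathbf e_1=\mathbf e_1-\sqrt Vu,\qquad \tau=|v|.
$$

Then $\log\tau^2=W_n-t$. Given the walk, the direction $\hat v$ of $v$ is uniform, and $\log\tau^2$ is independent of it and uniform on an interval of length $2h$.

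Comparing polar coordinates about $0$ and about $\mathbf e_1$ gives

$$
d(\log\tau^2)\,d\hat v=\tau^{-2N}V^{N-1}\,dV\,du,
$$

where $d\hat v$ and $du$ are uniform probability measures. Also $\tau^{-2}=e^{t-W_n}\lesssim T$. So (12) and (14) give

$$
\tilde{\mathbb E}f\lesssim\frac1h\int_0^\infty\! dV\!\int\! du\;\tau^{2-2N}\Big(1+\frac{|u_1|^2}\sigma\Big)\,
\mathbb E_0\big[f(V,T)T^3;\ |W_n-s-\log\tau^2|\le h\big]. \tag{15}
$$

The inner expectation is over the walk only.

Newton's theorem in $\mathbb R^{2N}$ states that $\int\tau^{2-2N}du=\min(1,V^{1-N})$. Taking $f=T^p$ and using (13), we get $\tilde{\mathbb E}T^p\lesssim(\sigma h)^{-1}\le N^{1+\varepsilon}$. This proves the second assertion.

Now let $V\le h$. We have $\tau^2=1-|u_1|^2+|u_1-\sqrt V|^2\in[1/4,9/4]$. Under the probability measure $\tau^{2-2N}du$, the coordinate $u_1$ has density

$$
\frac{N-1}{\pi\tau^2}\Big(1-\frac{|u_1-\sqrt V|^2}{\tau^2}\Big)^{N-2}\le CNe^{-cN|u_1-\sqrt V|^2}.
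$$

Outside a set of negligible measure, $|u_1-\sqrt V|\le N^{-1/2}\log N$. There we have $|u_1|^2\le4h$ and $|\log\tau^2|\le Ch$.

For such $u$, the event in (15) implies $|W_n-s|\le Ch$. By (9), this has probability $\lesssim h$. Hölder's inequality and (13), with $p$ arbitrarily large, give $\mathbb E_0[T^3;|W_n-s|\le Ch]\lesssim h$. Taking $f=\mathbf 1\{V\le x\}$ in (15) proves the first assertion. ∎

### 3.3 Proof of Proposition 7

Let $\zeta=t/2+i\vartheta$ and $z=e^{\zeta/n}$, so that $w=z^{-n}$. For $0\le a<n$,

$$
G^{b-a,b}(z)=z^{-a-1}\,Y_{b-a}\cdots Y_{b-1}\,(I-wY_{b-n}\cdots Y_{b-1})^{-1}. \tag{16}
$$

After relabelling the factors, Lemma 8 applies to every column of $G$. By transposition it also applies to every row.

Call a random variable $Z\ge0$ *tame* if there is $C$ such that $\tilde{\mathbb E}Z^p\le N^C$ for every fixed $p$ and all large $N$. Finite products of tame variables are tame. So are maxima of polynomially many uniformly tame variables.

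By (16) and the bound on $T$, the ratios of the Hilbert–Schmidt norms of two blocks in the same block column are uniformly tame. The same holds within a block row, and hence for any two blocks. So, with

$$
R=N^{-1/2}\|(I-wY_1\cdots Y_n)^{-1}\|_{\rm HS},
$$

we have $\max_{a,b}\|G^{ab}\|_{\rm HS}\le Z\sqrt NR$ for a tame $Z$.

Let $G^\circ$ be $G$ with each diagonal block replaced by its traceless part, and let $M(z)=\max_{u,v}|G^\circ_{uv}(z)|$. The law of $G$ is invariant under $G^{ab}\mapsto U_aG^{ab}U_b^*$, where the $U_a$ are independent Haar unitaries.

For a fixed matrix $B$, assumed traceless if $a=b$, each entry of $U_aBU_b^*$ has $L^p$ norm at most $C_p\|B\|_{\rm HS}/N$. To see this, represent uniform unit vectors as normalised Gaussian vectors and use the standard moment bounds for centred Gaussian quadratic forms. Off-diagonal entries with $a=b$ follow by polarisation. Consequently

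$$
M\le ZR/\sqrt N\quad\text{for a tame }Z. \tag{17}
$$

For a uniform unit vector $\mathbf e$ and a fixed matrix $B$, we have $\mathbb E|B\mathbf e|^4\le2(\mathbb E|B\mathbf e|^2)^2$. The Paley–Zygmund inequality and Lemma 8 give

$$
\tilde{\mathbb P}(R^2\ge2/x)\le8\,\tilde{\mathbb P}(V\le x)\lesssim x\qquad(0<x\le h).
$$

Hence $\tilde{\mathbb E}[R;R>2h^{-1/2}]\lesssim h^{1/2}$ and $\tilde{\mathbb E}R^{3/2}\le N^C$. By Hölder's inequality, $\tilde{\mathbb E}[ZR;Z>N^\varepsilon]$ is negligible. With $\Lambda=2N^\varepsilon(hN)^{-1/2}$, (17) now gives

$$
\tilde{\mathbb E}[M;M>\Lambda]\lesssim N^\varepsilon(h/N)^{1/2}. \tag{18}
$$

On the event (10), $M$ is a subharmonic function of $\zeta$ in the strip $|\operatorname{Re}\zeta-s/2|\le h/2$. By (16), it is $2\pi i$-periodic. The sub-mean value inequality on discs of radius $h/2$ gives

$$
\sup_\Gamma M\le\Lambda+\frac8h\,\mathbb E_{t,\vartheta}[M;M>\Lambda].
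$$

By (18) and Markov's inequality, with probability $1-o(1)$,

$$
\sup_\Gamma M\le N^{2\varepsilon}(hN)^{-1/2}\le N^{3\varepsilon}(nN)^{-1/4}.
$$

Together with (11), this proves the proposition. ∎

## 4. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** By decreasing $\alpha$, we may assume $\alpha\le3$ in case 1 and $\alpha\le4$ in case 2. In case 2 put $\gamma=1$. In both cases the entries match complex Gaussians up to order $m$, and (6) holds for small $\varepsilon$.

It suffices to work along subsequences on which $\sigma$ converges in $[0,\infty]$. Fix $y\in\mathbb R$. In regimes (b) and (c), set $d=y$. In regime (a), set

$$
d=\sqrt L+\frac{y-\log(\sqrt{2\pi}L)}{\sqrt L}.
$$

In this last case $e^{-d^2/2}\le\sqrt{2\pi}\,e^{-y}\sigma L$. So (7) holds in all three regimes.

With $r$ as in Section 3, the event $\{D_N\le d\}$ is $\{\nu(\mathbf X)=0\}$. Proposition 4 with $\ell=\ell_0$, Proposition 7 and (6) show that its probability differs from the Gaussian one by $o(1)$. Thus (a), (b) and (c) hold for $\rho_N$. The limit distribution functions are continuous, so the convergence is uniform in $y$. This proves (1). ∎

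**Proof of Theorem 2.** Treat $n=N$ as the case $\gamma=1$. Take a rapidly increasing sequence $N_k$ and write $n_k=n(N_k)$. Put $u_k=(\log N_k)^{-1/4}$ if $\gamma<1$, and $u_k=\log N_k$ if $\gamma=1$. Define

$$
p_k=\frac{2^{-k}}{n_kN_k^2},\qquad \delta_k=\frac{u_k}{\sqrt{n_kN_k}},\qquad b_k=\sqrt{\delta_k/p_k}\qquad(k\ge1).
$$

Let $\xi$ be rotation-invariant, with $|\xi|=b_k$ with probability $p_k$. With the remaining probability let $|\xi|=b_0$, where $b_0$ is chosen so that $\mathbb E|\xi|^2=1$. Then

$$
p_kb_k^\alpha=2^{k(\alpha/2-1)}\,u_k^{\alpha/2}\,n_k^{\alpha/4-1}N_k^{3\alpha/4-2}.
$$

If $N_k$ grows fast enough, this is summable for $\alpha=\alpha_c(\gamma)$ when $\gamma<1$, and for all $\alpha<3$ when $\gamma=1$. We may also arrange that $\max_{j<k}b_j\le\log N_k$.

Take $N=N_k$. With probability at least $1-2^{1-k}$, every entry has $|\xi|\in\{b_0,\dots,b_{k-1}\}$. Conditionally on this event, the variables $\xi$ are i.i.d., rotation-invariant and bounded by $\log N$. Their variance is

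$$
v_k=\frac{1-\sum_{j\ge k}\delta_j}{1-\sum_{j\ge k}p_j}\in\Big[\frac12,\,1-\frac{\delta_k}2\Big].
$$

Theorem 1 applies after division by $\sqrt{v_k}$. Up to $o(1)$ in Kolmogorov distance, $D_N$ is therefore distributed as its Gaussian counterpart shifted by $n\sigma^{-1}\log v_k\le-u_k/2$.

By (a) and (b), the Gaussian counterpart fluctuates on scale $(\log N)^{-1/2}$ if $\gamma<1$, and on scale 1 if $\gamma=1$. In both cases the scale is $o(u_k)$. So the distance in (1) tends to 1 along $N_k$. ∎

## 5. General entries: proof of Theorem 3

We may assume $\alpha\le3$, and that $\varepsilon<(1-\gamma)/2$ is small enough for (6). Let each $y_e$ be Gaussian with the same real covariance matrix as $x_e$. Then $\mathbb E|y_e|^2=1/N$ and $|\mathbb Ey_e^2|\le1/N$. Put

$$
r=\exp\frac{N^\varepsilon}{\sqrt{nN}},\qquad k_*=\lfloor N^{-\varepsilon/2}\sqrt{nN}\rfloor,\qquad k_0=\lfloor N^{-\varepsilon}/\sigma\rfloor .
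$$

Then $k_0\to\infty$, $3k_0n\le k_*$ and $r^n=e^{N^\varepsilon\sigma}$. For the lower bound on $\rho_N$ we use the statistic

$$
\Theta(\mathbf X)=\sum_k\frac{c_k}k\operatorname{tr}(X_1\cdots X_n)^k,\qquad c_k=r^{-nk}\Big(1-\frac{|k-2k_0|}{k_0}\Big)_+ .
$$

**Lemma 9.**

1. For a fixed positive integer $p$, any indices $u,v$ and any coefficients $|a_k|\le1$,
$$\mathbb E\Big|\sum_{k=1}^{k_*}a_k(\mathbf Y^k)_{uv}\Big|^{2p}\le C_p\Big(\frac{k_*}{nN}\Big)^p.$$
2. For every $\delta>0$, we have $\limsup_N\mathbb P(|\Theta(\mathbf Y)|\le\delta)\le C\delta$.

*Proof.* **Part 1.** Expand the moment as a sum over $2p$ walks from $u$ to $v$, and apply Wick's formula. A *configuration* consists of the lengths of the walks and a pairing of their steps, where paired steps start in the same layer.

Identify the tails of paired steps, and likewise their heads. Also identify all initial points, and all terminal points. Call a resulting class of points *free* if it contains no initial or terminal point. After summing over indices, a configuration contributes at most $N^{\#\text{free classes}-\#\text{pairs}}$ in modulus.

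Every free class has even size. Call it *plain* if it has size 2. Cut the walks at all points outside plain classes. The resulting pieces are matched in couples, and the two pieces of a couple are paired step by step.

Let $J$ be the number of couples, and let $2j_a$ be the number of interior cut points in layer $a$. The numbers of couples starting and ending in layer $a$ are

$$
j_a^+=j_a+p\,\mathbf 1\{u\text{ is in layer }a\},\qquad j_a^-=j_a+p\,\mathbf 1\{v\text{ is in layer }a\}.
$$

Thus $J=p+\sum_aj_a$. Also $J=\#\text{pairs}-\#\text{plain classes}$.

A free class that is not plain has at least four points. So the contribution of a configuration is at most $N^{-p-\sum_aj_a/2}$. For the same reason, $j_a\ne1$ except possibly in the layers of $u$ and $v$.

Given $(j_a)$, read the walks in order. The configuration can be reconstructed from the following data.

- For each piece, whether it is the first of its couple and whether it ends a walk. There are at most $16^J$ choices.
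- The set of end positions of first pieces. Each layer has at most $Ck_*/n$ possible positions, so there are at most $\prod_a(Ck_*/n)^{j_a^-}/j_a^-!$ choices.
- The partner of each second piece, which also determines its length. There are at most $\prod_a(j_a^+)^{j_a^+}$ choices.

Since $\prod_a(j_a^+)^{j_a^+}/j_a^-!\le e^JJ^p$, there are at most $(C_pk_*/n)^J$ configurations. Put $x=C_pk_*/(n\sqrt N)$, so that $nx^2\to0$. Summing over $(j_a)$ bounds the moment by

$$
\Big(\frac{C_pk_*}{nN}\Big)^p(1-x)^{-2}(1+2x^2)^n .
$$

This proves part 1.

**Part 2.** A joint cumulant of $q$ copies of $\Theta$ or $\bar\Theta$ is the Wick sum over connected configurations of $q$ closed walks. Now all classes are free.

Suppose some class is not plain. By connectedness, every walk then has a cut point, and we re-root it at one. For a walk of length $kn$, the $k$ possible positions of the original root are absorbed by the coefficient $c_k/k$.

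The count above applies with $j_a^\pm=j_a\ne1$ and $J=\sum_aj_a>0$. There is an extra factor of at most $J^q$ for the layers of the new roots. Each configuration has weight at most $N^{-J/2}$. With $x=C_qk_*/(n\sqrt N)$, these configurations contribute at most $(1+2x^2)^n-1=o(1)$.

If all classes are plain, the identified graph is a directed cycle covered twice. Then either $q=1$, or $q=2$ and the two walks have the same length $kn$, with $k$ possible alignments. These contributions are bounded. Their contribution to $\mathbb E|\Theta-\mathbb E\Theta|^2$ is exactly $\sum_kc_k^2/k$, which is bounded below by a positive constant.

So all cumulants of order at least 3 tend to zero, and those of orders 1 and 2 are bounded. Every subsequential limit of $\Theta(\mathbf Y)$ is thus a Gaussian vector in $\mathbb R^2$ with total variance bounded below. Part 2 follows. ∎

**The Gaussian resolvent.** By Lemma 9(1), outside an event of negligible probability, all entries of $\mathbf Y^k$ with $1\le k\le k_*$ have modulus at most 1. In particular, $z^{-k_*}\mathbf Y^{k_*}$ has negligible operator norm for $|z|\ge r$. Hence $\mathbf Y$ has no eigenvalue in $|z|\ge r$, and

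$$
G_{\mathbf Y}(z)=\Big(\sum_{k=0}^{k_*-1}z^{-k-1}\mathbf Y^k\Big)\big(I-z^{-k_*}\mathbf Y^{k_*}\big)^{-1}.
$$

On the same event, the entries of the sum are $k_*^2$-Lipschitz along $\Gamma$. Apply Lemma 9(1) on a net of polynomial size, noting that $(k_*/(nN))^{1/2}\le N^{-\varepsilon/4}(nN)^{-1/4}$. This shows that $\mathcal R_\varepsilon\cap\{\nu(\mathbf Y)=0\}$ fails with negligible probability.

**The upper bound.** Proposition 4 and (6) now give $\mathbb P(\rho_N\le e^{N^\varepsilon\sigma})\to1$.

**The lower bound.** Let $\kappa(z)=\sum_kc_kz^{nk}$. On $\Gamma$, its modulus is a Fejér kernel in the variable $n\arg z$, so $|\kappa|$ has mean 1. If $\nu(\mathbf X)=0$ and $\|G\|<\infty$, then $\Theta(\mathbf X)$ is the mean over $\Gamma$ of $-\kappa(z)\log\det(I-\mathbf X/z)$. Here the logarithm is the branch vanishing at infinity.

For $|x|\theta_e\le1/2$, adding $xE_e$ therefore changes $\Theta$ by the mean of $-\kappa\log(1-xG_{ji})$. This is a power series in $x$ whose $k$-th coefficient has modulus at most $\theta_e^k$.

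Fix $\delta>0$. Choose a smooth $\psi:\mathbb C\to[0,1]$ that vanishes on the disc of radius $\delta$ and equals 1 outside the disc of radius $2\delta$. By the previous paragraph, (4) also holds for

$$
F=\mathbf 1\{\nu=0\}\,H(G/\ell_0)\,\psi(\Theta).
$$

The rest of Section 2.3 is unchanged, and gives $\mathbb EF(\mathbf X)\ge\mathbb EF(\mathbf Y)-o(1)$. By Lemma 9(2),

$$
\mathbb P(|\Theta(\mathbf X)|\ge\delta)\ge1-C\delta-o(1).
$$

If $\rho_N\le1$, then $|\Theta(\mathbf X)|\le2N\rho_N^{k_0}$. So $|\Theta(\mathbf X)|\ge\delta$ implies

$$
\rho_N\ge\big(\delta/(2N)\big)^{1/k_0}\ge1-N^{2\varepsilon}\sigma .
$$

Since $\delta$ and $\varepsilon$ can be arbitrarily small, the first assertion of Theorem 3 follows.

**The almost sure bound.** Assume (M$_\alpha$) for every exponent. Define

$$
\Omega(\ell)=\{\nu=0,\ \|G\|\le\ell\},\qquad \pi(\ell)=\sup_{t\in[0,1]}\mathbb P(\mathbf X^t\notin\Omega(\ell)).
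$$

Repeat Section 2.3 with $S=\{0\}$, so that $\mathbf 1_{\Omega(\ell)}\le F\le\mathbf 1_{\Omega(4\ell)}$.

If $Z_e\in\Omega(\ell/2)$, then (2) gives $\Delta_e\ge-\mathbf 1\{|x_e|>c_0/\ell\}$. In Case 2 we may therefore restrict to $Z_e\notin\Omega(\ell/2)$. By (2) again, the middle expectation in (5) can then be restricted to $\mathbf X^t\notin\Omega(\ell/4)$. Integrating in $t$ gives

$$
\pi(4\ell)\le K\mu\ell^\alpha\,\pi(\ell/4)+\mathbb P(\mathbf Y\notin\Omega(\ell))+\sum_e\big[\mathbb P(|x_e|>c_0/\ell)+\mathbb P(|y_e|>c_0/\ell)\big].
$$

Take $\ell=16^j\ell_0$ with $j\ge0$ fixed. By (6), the coefficient of $\pi(\ell/4)$ is $O(N^{-c})$. The other terms are negligible, by the Gaussian estimate and Markov's inequality with high moments. Induction gives $\pi(4\cdot16^j\ell_0)=O(N^{-cj})$ for every fixed $j$.

Hence $\mathbb P(\rho_N>e^{N^\varepsilon\sigma})$ is negligible for every small $\varepsilon$. The Borel–Cantelli lemma completes the proof. ∎
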